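\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\tb}{\widetilde{\beta}}
\newcommand{\tn}{\widetilde{\nu}}
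\newcommand{\tL}{\widetilde{L}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\sS}{\mathsf{S}}

\title[Self-extensions for quiver Hecke algebras]{Self-extensions for cyclotomic quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a symmetric quiver Hecke algebra over an arbitrary field. We determine all the cyclotomic quotients $R^\La(\beta)$, of any level, which have a simple module with a non-split self-extension. Such a module exists if and only if the framed Dynkin graph has a multiple edge on the support of $\La-\mu^+$, where $\mu^+$ is the dominant conjugate of $\La-\beta$. We deduce that a block of an Ariki--Koike algebra has no loop in its Ext-quiver if and only if the cyclotomic $q$-Schur algebra is a $0$-faithful cover of it. This proves, for these covers, a criterion conjectured by Bowman, De Visscher, Dell'Arciprete, Hazi, Muth and Stroppel.
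\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The quiver Hecke algebras $R(\beta)$ of Khovanov--Lauda and Rouquier (\cite{KL09,KL11,R08}) have finite-dimensional quotients $R^\La(\beta)$, which categorify the integrable highest weight module $V(\La)$ (\cite{KK12}). In type $A$ these quotients are the blocks of the Ariki--Koike algebras and of their degenerate versions (\cite{BK09}). Their simple modules are classified, but little is known about the extensions between them. We say that an algebra \emph{has a loop} if $\Ext^1(L,L)\ne0$ for some simple module $L$, and we ask which algebras $R^\La(\beta)$ have one.

The question is classical at level one. Kleshchev and Martin conjectured that symmetric groups have no loops in odd characteristic, and many cases are treated in \cite{KS99,GKM22,Mo25}. At higher level loops do occur, as one sees in the quivers of small blocks computed in \cite{AIP,ASW}. Bowman, De Visscher, Dell'Arciprete, Hazi, Muth and Stroppel \cite{BDDHMS} determined the quivers of the Khovanov arc algebras, which are Morita equivalent to blocks of level two. They observed that loops are absent exactly when the quasi-hereditary cover is $0$-faithful in the sense of \cite{R08b}. They conjectured the same equivalence for the symmetric algebras covered by anti-spherical Hecke categories, and they expect it for the singular Hecke categories as well.

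\medskip
Our first aim is to answer the question for every symmetric quiver Hecke algebra. Add to the Dynkin graph a vertex $\infty$, joined to each vertex $i$ by $\ang{h_i,\La}$ edges. Let $\mu=\La-\beta$, and let $\mu^+$ be the dominant weight in the Weyl group orbit of $\mu$. Let $\Gamma(\mu)$ be the full subgraph on $\infty$ and the support of $\La-\mu^+$. Theorem~\ref{th:main} says that
\[
R^\La(\beta)\text{ has a loop}\quad\Longleftrightarrow\quad\Gamma(\mu)\text{ has a multiple edge.}
\]
There is no restriction on the graph, the level, the weight or the field. The Kleshchev--Martin statement is the special case of a cycle of length $p\ge3$ and $\La=\La_0$.

Our second aim is the comparison with faithfulness. Theorem~\ref{th:AK} shows that a block of an Ariki--Koike algebra has no loop if and only if its cyclotomic $q$-Schur cover is $0$-faithful. This happens if and only if the Specht modules in the block are pairwise non-isomorphic. Thus the criterion of \cite{BDDHMS} holds for all these covers. We do not treat Hecke categories of other Coxeter types.

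\medskip
The vanishing of self-extensions rests on an idea of Kashiwara, Kim, Oh and Park \cite{KKOP}. In order to invert the determinantial modules as braiders, they deform these modules over $\bk[z]$. They lift the weight and the function $\ep_i$ to polynomials $\chi_i$ and $\mathfrak e_i$, and they follow these polynomials along a Weyl group orbit. We apply this method over $\bk[z]/(z^2)$ to arbitrary simple modules, and we use it to obstruct deformations. Evaluating a braider on $R(\al_j)$ shows that the first-order terms of the $\chi_i$ are transformed by the reflection $s_j$ (Proposition~\ref{prop:refl}). For a minimal self-extension, these terms form a non-zero multiple of a simple root, and one reflection then gives a contradiction. We use the braider and the polynomials, but not the localized category itself. The reduction by maximal divided powers is a basic tool of \cite{GKM22}, and formulas close to ours appear in \cite[\S5]{KK12} and \cite{BSW}.

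For the existence of self-extensions, we separate two parallel edges by parameters $q$ and $q^{-1}$. For generic $q$, the deformed algebra is governed by a covering graph. We prove that the simple modules of extremal weight for this graph stay simple at $q=1$ (Proposition~\ref{prop:spec}). A simple module without self-extensions has at most one deformation, which must then be invariant under $q\mapsto q^{-1}$. We show that this invariance fails. The proof of Proposition~\ref{prop:spec} uses a version of Webster's weighted KLR algebras \cite{W19} and adapts the extremal loadings of \cite{W17}. Our description of these algebras by divisibility conditions follows \cite{GKV}, and the vertex $\infty$ comes from \cite{CB}.

\medskip
The plan of the paper is as follows. Section~1 fixes the notation. In Section~2 we study the polynomials attached to a self-extension and prove the vanishing theorem. In Section~3 we construct self-extensions. Section~4 treats Ariki--Koike algebras.

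\section{Preliminaries}

\subsection{Graphs and weights}

Let $\Gamma$ be a locally finite graph with vertex set $I$, in which no edge joins a vertex to itself. Let $m_{ij}$ be the number of edges between $i$ and $j$. The associated Kac--Moody algebra has Chevalley generators $e_i,f_i$, simple roots $\al_i$ and simple coroots $h_i$, with $\ang{h_i,\al_j}=-m_{ij}$ for $i\ne j$. We write $W$ for the Weyl group and set $\mathsf Q_+=\sum_i\Z_{\ge0}\al_i$. We write $\mu\le\la$ if $\la-\mu\in\mathsf Q_+$.

Fix a dominant weight $\La$ with $\ang{h_i,\La}=0$ for almost all $i$. The \emph{framed graph} $\Gamma^\infty$ has one more vertex $\infty$, and $m_{\infty i}=m_{i\infty}=\ang{h_i,\La}$. We fix a total order on its vertices.

\begin{df}
For a weight $\mu$ of $V(\La)$, let $\mu^+$ be the dominant weight in $W\mu$, and set $J(\mu)=\supp(\La-\mu^+)\subset I$. We denote by $\Gamma(\mu)$ the full subgraph of $\Gamma^\infty$ on $J(\mu)\cup\{\infty\}$.
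\end{df}

By \cite[Proposition 11.2]{Kac}, a dominant weight $\la\le\La$ is a weight of $V(\La)$ if and only if
\begin{equation}\label{eq:kac}
\text{each component of $\supp(\La-\la)$ contains some $i$ with $\ang{h_i,\La}>0$.}
\end{equation}
In particular $\Gamma(\mu)$ is connected.

\begin{lem}\label{lem:string}
Let $\la$ be a weight of $V(\La)$ and let $\mu=\la-a\al_i$ with $0\le a\le\ang{h_i,\la}$. Then $\mu^+\le\la^+$, and hence $J(\la)\subset J(\mu)$. If $0<a<\ang{h_i,\la}$, then $\mu^+\ne\la^+$.
\end{lem}

\begin{proof}
For $w\in W$, the weight $w\mu$ lies on the segment between $w\la$ and $ws_i\la$, and both of these are $\le\la^+$. The last assertion follows from $(\la,\la)-(\mu,\mu)=2a(\ang{h_i,\la}-a)$.
\end{proof}

Let $v\ne0$ be a vector of weight $\mu$ in an integrable module, and set $\ep_i(v)=\max\{r\mid e_i^rv\ne0\}$. The representation theory of $\mathfrak{sl}_2$ gives
\begin{equation}\label{eq:sl2}
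\max\{r\mid f_i^rv\ne0\}=\ep_i(v)+\ang{h_i,\mu}.
\end{equation}

\subsection{Quiver Hecke algebras}

Take polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over a commutative domain, with $Q_{ii}=0$ and $Q_{ij}\ne0$ for $i\ne j$. Let $\beta\in\mathsf Q_+$ have height $n$, and let $I^\beta$ be the set of words $\nu=(\nu_1,\dots,\nu_n)$ with $\sum_k\al_{\nu_k}=\beta$. The \emph{quiver Hecke algebra} $R(\beta)$ is generated by orthogonal idempotents $e(\nu)$ $(\nu\in I^\beta)$ with sum $1$, by elements $x_1,\dots,x_n$ which commute with each other and with the $e(\nu)$, and by $\tau_1,\dots,\tau_{n-1}$. The other relations are
\begin{gather*}
\tau_ke(\nu)=e(s_k\nu)\tau_k,\qquad \tau_k\tau_l=\tau_l\tau_k\quad(|k-l|>1),\\
\tau_k^2e(\nu)=Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})e(\nu),\\
(\tau_kx_l-x_{s_k(l)}\tau_k)e(\nu)=\delta_{\nu_k,\nu_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(\nu),\\
(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(\nu)
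=\delta_{\nu_k,\nu_{k+2}}\,\overline Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1},x_{k+2})e(\nu),
\end{gather*}
where $\overline Q_{ij}(u,v,w)=(Q_{ij}(u,v)-Q_{ij}(w,v))/(u-w)$.

Unless stated otherwise, the base ring is a field $\bk$ and $R$ is \emph{symmetric}:
\[
Q_{ij}(u,v)=(u-v)^{m_{ij}}\qquad(i<j).
\]
Multiplying these polynomials by non-zero scalars only rescales the generators $\tau_ke(\nu)$. We ignore the grading. We write $M\circ N$ for the convolution product, and $u\boxtimes v$ for the image of $u\otimes v$ in it. The sum of the $e(\nu)$ for which $\nu$ ends with $a$ letters $i$ is denoted by $e(*,i^a)$.

The \emph{intertwiners} are defined by
\[
\ph_ke(\nu)=\begin{cases}(\tau_k(x_k-x_{k+1})+1)e(\nu)&\text{if }\nu_k=\nu_{k+1},\\ \tau_ke(\nu)&\text{otherwise.}\end{cases}
\]
They satisfy (see \cite[\S3.2]{KKOP})
\begin{equation}\label{eq:int}
\ph_kx_l=x_{s_k(l)}\ph_k,\qquad
\ph_k^2e(\nu)=\bigl(Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})+\delta_{\nu_k,\nu_{k+1}}\bigr)e(\nu).
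\end{equation}

\subsection{Cyclotomic quiver Hecke algebras}\label{sec:cyc}

Set $a^\La=\sum_\nu x_1^{\ang{h_{\nu_1},\La}}e(\nu)$. The \emph{cyclotomic quiver Hecke algebra} $R^\La(\beta)$ is the quotient of $R(\beta)$ by the two-sided ideal generated by $a^\La$. It is finite-dimensional, and the $x_k$ are nilpotent in it. Its modules are taken to be finite-dimensional, and they are said to have weight $\La-\beta$. Our conventions are those of \cite{KK12}, and are the mirror image of those of \cite{KKOP}.

Let $E_iM=e(*,i)M$, and let $F_i$ be the left adjoint of $E_i$ on cyclotomic modules. We have $E_i^a\simeq(E_i^{(a)})^{\oplus a!}$ and $F_i^a\simeq(F_i^{(a)})^{\oplus a!}$, where $E_i^{(a)}$ and $F_i^{(a)}$ are the divided powers.

\begin{thm}[\cite{KK12}]\label{th:KK}
The functors $E_i$ and $F_i$ are exact, and they make the rational Grothendieck group of $\bigoplus_\beta R^\La(\beta)$ into a module isomorphic to $V(\La)$. On modules of weight $\mu$, with $m=\ang{h_i,\mu}$, we have
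\[
E_iF_i\simeq F_iE_i\oplus\mathrm{id}^{\oplus m}\quad(m\ge0),\qquad
F_iE_i\simeq E_iF_i\oplus\mathrm{id}^{\oplus(-m)}\quad(m\le0).
\]
\end{thm}

We also use the following facts from \cite{KL09,KL11}. Every simple $R^\La(\beta)$-module is absolutely simple. The characters $(\dim e(\nu)L)_\nu$ of the simple modules $L$ are linearly independent. If $L$ is simple and $a=\ep_i([L])$, then $E_i^{(a)}L$ is simple. Finally, the nil-Hecke algebra $R(a\al_i)$ is $\End_Z(P)$, where $P$ is the polynomial ring in $a$ variables and $Z$ is the ring of symmetric polynomials. We set $L(i^a)=\bk\otimes_ZP$.

\begin{rem}\label{rem:frame}
Take any polynomials $Q_{ij}$ for $\Gamma^\infty$. Consider the modules over its quiver Hecke algebra at $\al_\infty+\beta$ which are killed by $x_1$ and by every $e(\nu)$ with $\nu_1\ne\infty$. The element $\tau_1$ acts on them by zero. The defining relations show that these are precisely the modules over the quotient of $R(\beta)$ by the relations $Q_{\infty\nu_1}(0,x_1)e(\nu)=0$. For the symmetric polynomials $Q_{ij}$, this quotient is $R^\La(\beta)$.
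\end{rem}

\section{Self-extensions and reflections}

\subsection{Polynomials attached to a self-extension}

Set $A=\bk[z]/(z^2)$. Let $L$ be a simple $R^\La(\beta)$-module, where $\beta=\sum_i\beta_i\al_i$ has height $n$. Let
\[
0\to L\to N\to L\to0
\]
be a self-extension of $R^\La(\beta)$-modules. We let $z$ act on $N$ by the composition $N\to L\to N$. Then $N$ is free over $A$, and $\End_{A\otimes R(\beta)}(N)=A$ because $\End(L)=\bk$.

The next definition is a first-order form of \cite[Definition 3.4]{KKOP}.

\begin{df}
For $i\in I$, let $\chi_i(N)\in A[t]$ be the polynomial by which the central element $\sum_\nu\prod_{\nu_k=i}(t-x_k)e(\nu)$ acts on $N$. Define $\xi_i(N)\in t^{-1}\bk[t^{-1}]$ by
\[
\chi_i(N)=t^{\beta_i}\bigl(1+z\,\xi_i(N)\bigr).
\]
\end{df}

Note that $\chi_i(N)$ is invertible in $A[t^{\pm1}]$. If $N$ splits, then every $\xi_i(N)$ vanishes.

Let $a=\ep_i([L])$. Then $N_0=E_i^{(a)}N$ is a self-extension of the simple module $L_0=E_i^{(a)}L$. With $P=\bk[x_{n-a+1},\dots,x_n]$ and $Z$ as in \S\ref{sec:cyc}, we have
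\begin{equation}\label{eq:morita}
e(*,i^a)N\simeq N_0\otimes_ZP.
\end{equation}
The ring $Z$ acts on $N_0$ through $A$. Hence $\prod_{k>n-a}(t-x_k)$ acts by a monic polynomial $\mathfrak e_i(N)\in A[t]$. Evaluating the central elements on \eqref{eq:morita}, we obtain
\begin{equation}\label{eq:factor}
\chi_i(N)=\mathfrak e_i(N)\,\chi_i(N_0),\qquad\chi_j(N)=\chi_j(N_0)\quad(j\ne i).
\end{equation}

\begin{lem}\label{lem:split}
Assume that $N$ does not split and that $N_0$ splits. Then $\xi_i(N)\ne0$, and $\xi_j(N)=0$ for all $j\ne i$.
\end{lem}

\begin{proof}
The second assertion follows from \eqref{eq:factor}. Suppose that $\xi_i(N)=0$. Then $\mathfrak e_i(N)=t^a$, and \eqref{eq:morita} gives
\[
e(*,i^a)N\simeq\bigl(L_0\otimes L(i^a)\bigr)^{\oplus2}.
\]
By adjunction there is a map $L_0\circ L(i^a)\to N$ whose composition with $N\to L$ is non-zero. It is surjective because $N$ does not split. On the other hand $E_iL_0=0$, so the shuffle formula gives $e(*,i^a)\bigl(L_0\circ L(i^a)\bigr)=L_0\otimes L(i^a)$. This space is too small to map onto $e(*,i^a)N$.
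\end{proof}

\subsection{Reflections}

Fix $j\in I$ and identify $R(\al_j)$ with $\bk[t]$. The module $Y=N\circ R(\al_j)$ is free over $\bk[t]$, and it contains $N[t]=N\boxtimes R(\al_j)$. The rule
\[
1\boxtimes u\longmapsto a^\La\tau_1\cdots\tau_n(u\boxtimes1)
\]
gives the homomorphism $R(\al_j)\circ N\to Y$ of \cite{KK12}. It is a braider datum in the sense of \cite[Proposition 4.1]{KKOP}, up to the mirror convention. We compute its composition with the crossing in the opposite direction.

\begin{lem}\label{lem:braider}
Assume that $E_jL=0$, and set
\[
\mathfrak f(t)=t^{\ang{h_j,\La}}\,\chi_j(N)^{-2}\prod_{l\ne j}\chi_l(N)^{m_{jl}}\in A[t^{\pm1}].
\]
Then we have
\[
\tau_n\cdots\tau_1\,a^\La\,\tau_1\cdots\tau_n(u\boxtimes1)=\pm\,\mathfrak f(t)(u\boxtimes1)\qquad(u\in N).
\]
In particular, $\mathfrak f(t)$ is a monic polynomial of degree $\ang{h_j,\La-\beta}$.
\end{lem}

\begin{proof}
We work in $Y[t^{-1}]$ and write $u$ for $u\boxtimes1$. We may assume that $u\in e(\nu)N$. For $1\le r\le n+1$, let $Y_r$ be the subspace on which $x_r-t$ and all $x_k$ with $k\ne r$ are locally nilpotent. The sum of the $Y_r$ is direct, and $N[t^{\pm1}]\subset Y_{n+1}$. The intertwiner $\ph_k$ maps $Y_k$ to $Y_{k+1}$ and $Y_{k+1}$ to $Y_k$. The element $x_k-x_{k+1}$ is invertible on both spaces. For $y$ in $e(\nu')Y_k$ or $e(\nu')Y_{k+1}$, we have
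\begin{equation}\label{eq:tau}
\tau_ky=\begin{cases}(\ph_k-1)(x_k-x_{k+1})^{-1}y&\text{if }\nu'_k=\nu'_{k+1},\\ \ph_ky&\text{otherwise.}\end{cases}
\end{equation}

Set $U_r=\ph_r\cdots\ph_nN[t^{\pm1}]\subset Y_r$. This space is stable under all the $x_k$ and under $\tau_1,\dots,\tau_{r-2}$. If $r\ge2$, it is killed by $a^\La$, because $a^\La$ commutes with $\ph_r,\dots,\ph_n$ and kills $N$.

Expand $\tau_1\cdots\tau_nu$ by \eqref{eq:tau}, starting from the right. If the term $-1$ is first chosen at $\tau_k$, the result lies in $U_{k+1}$. It stays there under $\tau_{k-1},\dots,\tau_1$, and it is then killed by $a^\La$. In the remaining term, each $k$ with $\nu_k=j$ contributes the factor $(x_k-t)^{-1}$ acting on $u$. Since $x_1$ acts on $U_1$ by $t$, we obtain
\[
y:=a^\La\tau_1\cdots\tau_nu=\pm\,t^{\ang{h_j,\La}}\chi_j(N)^{-1}\ph_1\cdots\ph_nu\ \in Y_1.
\]

Expand $\tau_n\cdots\tau_1y$ in the same way. If $-1$ is first chosen at $\tau_k$, the result lies in $Y_k$, and it stays there under $\tau_{k+1},\dots,\tau_n$. Hence
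\[
\tau_n\cdots\tau_1y\in\pm\,\chi_j(N)^{-1}\ph_n\cdots\ph_1y+\sum_{k\le n}Y_k.
\]
The left-hand side lies in $e(*,j)Y$. Since $E_jN=0$, the shuffle formula gives $e(*,j)Y=N[t]\subset Y_{n+1}$. So the component in $\sum_{k\le n}Y_k$ vanishes. Finally, \eqref{eq:int} gives
\[
\ph_n\cdots\ph_1\ph_1\cdots\ph_nu=\prod_{\nu_k\ne j}Q_{\nu_kj}(x_k,t)\,u=\pm\prod_{l\ne j}\chi_l(N)^{m_{jl}}\,u.
\]
This proves the formula. It shows that $\mathfrak f(t)N\subset N[t]$. Since $N$ is free over $A$, we get $\mathfrak f(t)\in A[t]$. Its leading term is read off from the definition.
\end{proof}

Part (ii) below is the analogue for self-extensions of the formula \cite[Proposition 3.25]{KKOP} for determinantial modules.

\begin{prop}\label{prop:refl}
Set $m=\ang{h_j,\La-\beta}$.
\begin{enumerate}[\rm(i)]
\item If $E_jL=0$, then $L'=F_j^{(m)}L$ is simple, $N'=F_j^{(m)}N$ is a self-extension of $L'$, and $E_j^{(m)}N'\simeq N$. If $F_jL=0$, the same holds with $E$ and $F$ exchanged and $m$ replaced by $-m$. In both cases, $N'$ splits only if $N$ does.
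\item If $E_jL=0$, then
\[
\xi_j(N')=-\xi_j(N)+\sum_{l\ne j}m_{jl}\,\xi_l(N).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Assume that $E_jL=0$, the other case being symmetric. We apply the Krull--Schmidt theorem to modules with their $A$-action. Theorem~\ref{th:KK} gives, by induction on $r\le m$,
\[
E_jF_j^rN\simeq(F_j^{r-1}N)^{\oplus r(m-r+1)}.
\]
Hence $E_j^{(m)}N'\simeq N$, compatibly with $z$. Similarly $E_j^{(m)}L'\simeq L$. By \eqref{eq:sl2}, the functor $E_j^{(m)}$ kills no composition factor of $L'$. So $L'$ is simple, and $\ep_j([L'])=m$.

(ii) We claim that $\mathfrak e_j(N')=\mathfrak f(t)$. Both are monic of degree $m$, so we may assume that $m>0$. By \eqref{eq:morita} we have $T:=e(*,j^m)N'\simeq N\otimes_ZP$, where $P=\bk[x_{n+1},\dots,x_{n+m}]$. The inclusion $N\otimes1\subset T$ induces a homomorphism
\[
Y\to e(*,j^{m-1})N',\qquad u\boxtimes t^r\mapsto u\otimes x_{n+1}^r.
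\]
Its target is killed by $a^\La$. So $\mathfrak f(x_{n+1})$ kills $N\otimes1$ by Lemma~\ref{lem:braider}. The same is true of $\mathfrak e_j(N')(x_{n+1})$, by its definition. The difference of the two polynomials has degree less than $m$, and $1,x_{n+1},\dots,x_{n+1}^{m-1}$ belong to a basis of $P$ over $Z$. Hence the difference is zero.

Now \eqref{eq:factor} gives
\[
\chi_j(N')\,\chi_j(N)=t^{\ang{h_j,\La}}\prod_{l\ne j}\chi_l(N)^{m_{jl}},
\]
and (ii) follows by comparing the coefficients of $z$.
\end{proof}

\subsection{Vanishing of self-extensions}

We say that $i\in I$ is \emph{critical} for a simple module $L$ if $E_iL\ne0$ and $F_iL\ne0$.

\begin{thm}\label{th:van}
Let $\mu=\La-\beta$ be a weight of $V(\La)$. If $\Gamma(\mu)$ has no multiple edge, then $R^\La(\beta)$ has no loop.
\end{thm}

\begin{proof}
Take a counterexample for which the pair $\bigl(\Ht(\La-\mu^+),\Ht(\La-\mu)\bigr)$ is lexicographically minimal. Let $N$ be a non-split self-extension of a simple module $L$ of weight $\mu$.

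Let $N'$ be any non-split self-extension of a simple module $L'$ of weight $\mu'\in W\mu$. We claim that
\begin{equation}\label{eq:crit}
\text{if $i$ is critical for $L'$, then $\xi_i(N')\ne0$ and $\xi_j(N')=0$ for $j\ne i$.}
\end{equation}
Indeed, set $a=\ep_i([L'])$ and $\la=\mu'+a\al_i$. Then $0<a<\ang{h_i,\la}$ by \eqref{eq:sl2}. Lemma~\ref{lem:string} shows that $\la^+>\mu^+$ and that $\Gamma(\la)$ has no multiple edge. Hence $E_i^{(a)}N'$ splits by minimality, and Lemma~\ref{lem:split} proves the claim.

Since $\beta\ne0$, there is some $i$ with $E_iL\ne0$. Every such $i$ is critical. Otherwise Proposition~\ref{prop:refl}~(i) would give a non-split self-extension of weight $s_i\mu>\mu$. By \eqref{eq:crit}, there is only one critical index $i$. Thus
\[
\xi_i(N)\ne0,\qquad\text{and}\qquad E_jL=0,\quad\xi_j(N)=0\quad(j\ne i).
\]
Set $v=[L]$ and $a=\ep_i(v)$. If $\mu+a\al_i=\La$, then $0<a<\ang{h_i,\La}$. In that case $J(\mu)=\{i\}$ and $m_{\infty i}\ge2$, contrary to the assumption. Therefore $e_je_i^av\ne0$ for some $j\ne i$. Since $e_jv=0$, we have $m_{ij}\ge1$.

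\medskip\noindent
\textbf{(Case 1):} Assume that $m_{ij}=1$. The Serre relation gives $e_je_i^av=a\,e_i^{a-1}e_je_iv$, so $e_je_iv\ne0$. Set $m=\ang{h_j,\mu}$, $L'=F_j^{(m)}L$ and $N'=F_j^{(m)}N$. The vector $e_iv$ has $h_j$-weight $m-1$ and is not killed by $e_j$. Hence \eqref{eq:sl2} gives
\[
e_i[L']=f_j^{(m)}e_iv\ne0.
\]
We also have $e_j^{(m)}f_i[L']=f_iv\ne0$. So $i$ is critical for $L'$, and $\xi_j(N')=0$ by \eqref{eq:crit}. But Proposition~\ref{prop:refl}~(ii) gives $\xi_j(N')=\xi_i(N)\ne0$.

\medskip\noindent
\textbf{(Case 2):} Assume that $m_{ij}\ge2$. Choose $w\in W$ with $w\mu=\mu^+$, and let $l\in I\setminus J(\mu)$. For $\al$ in the root lattice, let $\theta(\al)$ be the coefficient of $\al_l$ in $w\al$. If $\mu+\al$ is a weight, then $\mu^++w\al\le\La$, and so $\theta(\al)\le0$. This applies to $\al=\pm\al_i$ and to $\al=a\al_i+\al_j$. Hence $\theta(\al_i+\al_j)\le0$.

On the other hand, $-(\al_i+\al_j)$ is dominant, so $w(\al_i+\al_j)\ge\al_i+\al_j$. It follows that $l\ne i,j$. Thus $i,j\in J(\mu)$, and $\Gamma(\mu)$ has a multiple edge. This is again a contradiction.
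\end{proof}

\section{Specializations of simple modules}

\subsection{Covering graphs}\label{sec:cover}

Choose two vertices of $\Gamma^\infty$ which are joined by a multiple edge. We call them the \emph{marked pair}. For distinct vertices $i,j$ of $\Gamma^\infty$, let $\mathbf d_{ij}$ be the following list of $m_{ij}$ integers. It is $(1,-1,0,\dots,0)$ for the marked pair, and $(0,\dots,0)$ otherwise.

Let $\widetilde\Gamma^\infty$ be the graph with vertices $\infty=(\infty,0)$ and $(i,s)\in I\times\Z$. The number of edges between $(i,s)$ and $(j,s')$ is the multiplicity of $s-s'$ in $\mathbf d_{ij}$, and it is zero if $i=j$. We order the vertices lexicographically. This is the framed graph of a graph $\widetilde\Gamma$ and a dominant weight $\widetilde\La$. We write $\tR^\La(\tb)$ for the corresponding symmetric cyclotomic quiver Hecke algebras over $\bk$. The involution $\iota(i,s)=(i,-s)$ preserves these data, so it acts on their weights and on their simple modules.

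\begin{df}
A \emph{lift} of $\beta\in\mathsf Q_+$ is an element $\tb=\sum b_{i,s}\al_{(i,s)}$ such that $\sum b_{i,s}\al_i=\beta$ and $\tR^\La(\tb)\ne0$. Its \emph{energy} is $\sum s\,b_{i,s}$. A lift is \emph{minimal} if its energy is minimal among the lifts of $\beta$.
\end{df}

The support of a lift, together with $\infty$, is connected. Hence $b_{i,s}=0$ for $|s|>\Ht(\beta)$, and $\beta$ has only finitely many lifts.

Let $\cO=\bk[[q-1]]$, and let $K$ be its field of fractions. Set
\[
\widehat Q_{ij}(u,v)=\prod_{d\in\mathbf d_{ij}}\bigl((1+u)-q^d(1+v)\bigr)\qquad(i<j).
\]
Let $\hR^\La(\beta)$ be the cyclotomic algebra over $\cO$ attached to these polynomials in Remark~\ref{rem:frame}. Its reduction modulo $q-1$ is $R^\La(\beta)$. Its defining relations are fixed by the automorphism $q\mapsto q^{-1}$ of $\cO$.

\begin{prop}\label{prop:spec}
Let $\tb$ be a minimal lift of $\beta$. To each simple $\tR^\La(\tb)$-module $\tL$ one can attach an $\hR^\La(\beta)$-module $M$, free of finite rank over $\cO$, with the following properties.
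\begin{enumerate}[\rm(i)]
\item The joint eigenvalues of $1+x_1,\dots,1+x_n$ on $e(\nu)(K\otimes M)$ are the $(q^{s_1},\dots,q^{s_n})$, with multiplicities $\dim e\bigl((\nu_1,s_1),\dots,(\nu_n,s_n)\bigr)\tL$.
\item The $R^\La(\beta)$-module $L=M/(q-1)M$ is simple.
\item Non-isomorphic simple $\tR^\La(\tb)$-modules give non-isomorphic modules $L$.
\end{enumerate}
\end{prop}

The proof occupies the next two subsections.

\subsection{The category $\cW$}

Set $\sS=\{0,1,\dots,n\}$, where $n=\Ht(\beta)$. We first describe a quiver Hecke algebra $H$ on $n+1$ strands by operators. Its vertices form a totally ordered set, and we call them colours. Either $H$ is defined over $\cO$ and $\cP=\cO[x_a\mid a\in\sS]$, or $H$ is defined over $K$ and $\cP=K[[x_a\mid a\in\sS]]$. In the second case we allow power series in the generators $x_k$ of $H$. This completed algebra still acts on every finite-dimensional module on which the $x_k$ are nilpotent.

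An \emph{arrangement} is a colouring $c$ of $\sS$ together with a total order $\prec$ on $\sS$. Reading the colours in order gives a word. We identify the $k$-th polynomial generator of $H$ with $x_a$, where $a$ is the $k$-th element of $\sS$. Let $\Delta_c$ be the product of the $x_a-x_b$ over the pairs $a<b$ of equal colour.

Let $(c,\prec)$ and $(c',\prec')$ be arrangements with words $\nu$ and $\nu'$. For a permutation $w$ of $\sS$ with $c'\circ w=c$, set
\[
D_w=\prod Q_{c(a)c(b)}(x_{wa},x_{wb}),
\]
where the product runs over the pairs with $c(a)<c(b)$, $a\prec b$ and $wb\prec'wa$.

\begin{lem}\label{lem:op}
The space $e(\nu')He(\nu)$ is identified, compatibly with products, with the set of operators $f=\sum_{c'\circ w=c}f_w\,w$ such that
\[
f_w\in D_w\,\cP[\Delta_{c'}^{-1}]\qquad\text{and}\qquad f(\cP)\subset\cP.
\]
\end{lem}

\begin{proof}
We use the faithful polynomial representation of $H$ (\cite{KL11,R08}). In it, $\tau_ke(\nu)$ acts by $(x_k-x_{k+1})^{-1}(s_k-1)$ if $\nu_k=\nu_{k+1}$. It acts by $s_k\circ Q_{\nu_k\nu_{k+1}}(x_k,x_{k+1})$ if $\nu_k<\nu_{k+1}$, and by $s_k$ if $\nu_k>\nu_{k+1}$. The generators satisfy the two conditions. These conditions are stable under composition, because a pair inverted by a product is inverted by one of the factors.

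Conversely, let $f$ satisfy them. Let $\Delta_w$ be the product of the $x_{wa}-x_{wb}$ over the inverted pairs of equal colour, and call their number the length of $w$. The two orders identify the permutations $w$ with the elements of a product of symmetric groups, one for each colour. Since $f(\cP)\subset\cP$, the operator $f$ lies in the nil-Hecke algebra of this group. That algebra has a basis over $\cP$ of the form $\pm\Delta_w^{-1}w+(\text{shorter terms})$. So if $w$ has maximal length subject to $f_w\ne0$, then $f_w\in\Delta_w^{-1}\cP$. Since $D_w$ is prime to $\Delta_{c'}$, we get $f_w\in D_w\Delta_w^{-1}\cP$.

A reduced product of the $\tau_k$ representing $w$ acts by $\pm D_w\Delta_w^{-1}w+(\text{shorter terms})$. We subtract a multiple of it from $f$ and conclude by induction.
\end{proof}

Now fix a colouring $c$ of $\sS$ with $c(0)=\infty$ and $\sum_{a\ne0}\al_{c(a)}=\beta$. Let $G$ be the group of permutations of $\sS$ which preserve $c$. A \emph{point} is an element $p\in\mathbb R^\sS$ with $p_0=0$ and $p_a-p_b\notin\Z$ for $a\ne b$. The group $G$ acts on the points by permuting the coordinates. Set $X_a=1+x_a$ and
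\[
D(p',p)=\prod(X_a-q^dX_b).
\]
Here the product runs over the triples $(a,b,d)$ with $c(a)<c(b)$ and $d\in\mathbf d_{c(a)c(b)}$, counted with multiplicity, such that $p_a+d<p_b$ and $p'_a+d>p'_b$.

\begin{df}
Let $\cW$ be the $\cO$-linear category whose objects are the points. The morphisms from $p$ to $p'$ are the operators $f=\sum_{w\in G}f_w\,w$ such that
\[
f_w\in D(p',wp)\,\cO[X][\Delta_c^{-1}]\qquad\text{and}\qquad f(\cO[X])\subset\cO[X].
\]
\end{df}

This is a category because $D(p'',p)$ divides $D(p'',p')D(p',p)$. The objects $p$ and $wp$ are isomorphic. So are two points which are not separated by any of the finitely many hyperplanes $p_a+d=p_b$. Hence $\cW$ has finitely many isomorphism classes of objects. Its morphism spaces lie in a nil-Hecke algebra, so they are finitely generated over $\cO[X]$. A \emph{$\cW$-module} is an $\cO$-linear functor from $\cW$ to $\cO$-modules. We need two exact functors on such modules.

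\smallskip
For each word $\nu$ of weight $\al_\infty+\beta$, choose a point $p_\nu$ whose coordinates differ by more than $2n+1$, and whose colours give $\nu$ when read by increasing coordinate. By Lemma~\ref{lem:op}, the full subcategory on these points is the quiver Hecke algebra of $\Gamma^\infty$ for the polynomials $\widehat Q_{ij}$. We set $\Psi(\bX)=\bigoplus_\nu\bX(p_\nu)$. This is an idempotent truncation. So it sends a simple module to a simple module or to zero, and it distinguishes the simple modules which it does not kill.

\smallskip
Let $\sigma\in\Z^\sS$ with $\sigma_0=0$. Its \emph{content} is $\sum_{a\ne0}\al_{(c(a),\sigma_a)}$. The pair $(\sigma,p)$ defines an arrangement for $\widetilde\Gamma^\infty$: the colour of $a$ is $(c(a),\sigma_a)$, and $\sS$ is ordered by the numbers $p_a+\sigma_a$. Let $\tn(\sigma,p)$ be its word. For this arrangement we use the variables $y_a=q^{-\sigma_a}X_a-1$. If $d=\sigma_a-\sigma_b$, then
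\begin{equation}\label{eq:wall}
X_a-q^dX_b=q^{\sigma_a}(y_a-y_b),\qquad p_a+d-p_b=(p+\sigma)_a-(p+\sigma)_b.
\end{equation}

We say that $p$ is \emph{near} $-\sigma$ if $|p_a+\sigma_a|<1/2$ for all $a$. Two such points are separated only by hyperplanes with $d=\sigma_a-\sigma_b$. Hence, by \eqref{eq:wall} and Lemma~\ref{lem:op}, the morphisms between them include the operators of the symmetric quiver Hecke algebra of $\widetilde\Gamma^\infty$ over $\cO$. Choose one point near $-\sigma$ for each word $\tn(\sigma,p)$, and let $\Phi_\sigma(\bX)$ be the sum of the $\bX(p)$ over these points. It is a module over that algebra. Up to isomorphism, it depends only on the content of $\sigma$.

\subsection{Proof of Proposition~\ref{prop:spec}}

Regard $\tL_K=K\otimes\tL$ as a module for $\widetilde\Gamma^\infty$ by Remark~\ref{rem:frame}. Let $\Sigma$ be the set of $\sigma$ of content $\tb$. It is a single $G$-orbit. Set
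\[
\bM_K(p)=\bigoplus_{\sigma\in\Sigma}e\bigl(\tn(\sigma,p)\bigr)\tL_K.
\]
The summand of $\sigma$ vanishes unless its word begins with $\infty$, that is, unless
\begin{equation}\label{eq:supp}
p_a+\sigma_a>0\qquad\text{for all }a\ne0.
\end{equation}

\medskip\noindent
\textbf{(Step 1):} We make $\bM_K$ into a $\cW$-module. For a morphism $f\colon p\to p'$ and $\sigma,\sigma'\in\Sigma$, set $f^{\sigma'\sigma}=\sum_{w\sigma=\sigma'}f_w\,w$. Let $\cP_\sigma=K[[y]]$ be the completion of $K[X]$ at $X_a=q^{\sigma_a}$. These points are distinct for distinct $\sigma$, since $q$ is not a root of unity. The operator $f$ is linear over $K[X]^G$, so it extends to $\prod_{\sigma\in\Sigma}\cP_\sigma$. Its components are the $f^{\sigma'\sigma}$. Thus $f^{\sigma'\sigma}(\cP_\sigma)\subset\cP_{\sigma'}$.

In $\cP_{\sigma'}$, the element $X_a-q^dX_b$ is a unit unless $d=\sigma'_a-\sigma'_b$. By \eqref{eq:wall}, up to units, $D(p',wp)$ and $\Delta_c$ become the elements $D_w$ and $\Delta_{c'}$ of the arrangements of $(\sigma,p)$ and $(\sigma',p')$. So Lemma~\ref{lem:op} places $f^{\sigma'\sigma}$ in the completed quiver Hecke algebra of $\widetilde\Gamma^\infty$. We let $f$ act by the matrix $(f^{\sigma'\sigma})$. This is compatible with composition.

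The eigenvalues of the $X_a$ on $\bM_K$ lie in $\cO$. Hence finitely many vectors spanning $\bM_K$ generate a $\cW$-stable $\cO$-lattice $\bM$. Set $\overline\bM=\bM/(q-1)\bM$. It has finite length, and $X_0$ acts on it by $1$.

\medskip\noindent
\textbf{(Step 2):} We claim that $\Phi_\sigma(\overline\bM)\simeq\tL$ for $\sigma\in\Sigma$. Let $p$ be near $-\sigma$. If $\sigma'\in\Sigma$ satisfies \eqref{eq:supp}, then $\sigma'_a\ge\sigma_a$ for all $a$. The two vectors have the same sum, so $\sigma'=\sigma$. Hence $\Phi_\sigma(\bM_K)=\tL_K$. Both $\Phi_\sigma(\bM)$ and $\cO\otimes\tL$ are stable lattices in this module. Their reductions have the same composition factors, which proves the claim.

\medskip\noindent
\textbf{(Step 3):} We show that $\overline\bM$ is simple. Let $\bX$ be a composition factor of $\overline\bM$, and set
\[
T=\{-\lfloor p\rfloor\mid\bX(p)\ne0\},
\]
where the integer part is taken in each coordinate. By \eqref{eq:supp}, each element of $T$ is bounded above, coordinate by coordinate, by an element of $\Sigma$. Choose $\sigma'\in T$ with $\sum_a\sigma'_a$ maximal.

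Multiplying the fractional parts of a point by a small positive number does not change its isomorphism class. So $\Phi_{\sigma'}(\bX)\ne0$. Let $p$ be near $-\sigma'$, and assume that $\tn(\sigma',p)$ does not begin with $\infty$. Then $-\lfloor p\rfloor$ has a larger sum than $\sigma'$, and therefore $\bX(p)=0$. By Remark~\ref{rem:frame}, $\Phi_{\sigma'}(\bX)$ is a non-zero module over $\tR^\La(\tb')$, where $\tb'$ is the content of $\sigma'$.

Thus $\tb'$ is a lift of $\beta$, and its energy $\sum_a\sigma'_a$ is at least that of $\tb$. Since $\sigma'$ is bounded above by an element of $\Sigma$, it belongs to $\Sigma$. We have shown that the exact functor $\Phi_\sigma$, for $\sigma\in\Sigma$, kills no composition factor of $\overline\bM$. By Step 2, $\overline\bM$ is simple.

\medskip\noindent
\textbf{(Step 4):} Set $M=\Psi(\bM)$. Since $|\sigma_a|\le n$ for $\sigma\in\Sigma$, the vectors $p_\nu$ and $p_\nu+\sigma$ define the same order on $\sS$. So the words $\tn(\sigma,p_\nu)$ run once through the words of weight $\al_\infty+\tb$ lying over $\nu$. Hence $M$ is an $\hR^\La(\beta)$-module by Remark~\ref{rem:frame}, and (i) holds. The module $L=\Psi(\overline\bM)$ is non-zero, so it is simple. It determines $\overline\bM$, and therefore it determines $\tL$ by Step 2. \qed

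\subsection{Existence of self-extensions}

\begin{prop}\label{prop:asym}
Let $\mu=\La-\beta$ be a weight of $V(\La)$ such that $\Gamma(\mu)$ has a multiple edge. Take the end points of this edge as the marked pair. Then $\beta$ has a minimal lift $\tb$ with $\iota\tb\ne\tb$.
\end{prop}

\begin{proof}
Since $\Gamma(\mu)$ is connected, it contains a path of distinct vertices $\infty=i_0,i_1,\dots,i_r$ such that $\{i_{r-1},i_r\}$ is the marked pair. Set $\gamma=\al_{i_1}+\dots+\al_{i_r}$ and $\La'=\La-\gamma$. For $l\in I$, let $d_l$ be the number of edges from $l$ to the vertices of the path. Then $\ang{h_l,\La'}$ equals $d_l-2$ if $l$ is on the path, and $d_l$ otherwise. So $\La'$ is dominant, and $\mu^+\le\La'$.

\smallskip
We first show that $\mu$ is a weight of $V(\La')$. Otherwise, by \eqref{eq:kac}, there is a component $C$ of $\supp(\La'-\mu^+)$ with $\ang{h_l,\La'}=0$ for all $l\in C$. This support contains every vertex of $J(\mu)$ off the path. Each such vertex is connected, through such vertices, to a vertex $l$ off the path with $d_l>0$. Hence $C$ lies in the path, and $d_l=2$ for $l\in C$.

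Thus every vertex of $C$ has at most two edges inside $C$, and the first one has at most one. Let $\kappa$ be the part of $\La'-\mu^+$ supported on $C$. It follows that
\[
\sum_{l\in C}\ang{h_l,\mu^+}=-\sum_{l\in C}\ang{h_l,\kappa}<0,
\]
which is impossible.

\smallskip
Let $\widetilde V\simeq V(\widetilde\La)$ be the rational Grothendieck group of the algebras $\tR^\La(\tb)$. Grade it by giving the degree $\La-\beta'$ to all the lifts of $\beta'$. For fixed $i$, the vertices $(i,s)$ are pairwise non-adjacent. So the locally finite sums $\sum_se_{(i,s)}$ and $\sum_sf_{(i,s)}$ generate an integrable action of $\mathfrak{sl}_2$. Its Cartan element acts by $\ang{h_i,\la}$ in degree $\la$. This action commutes with $\iota$.

Let $\Pi$ be the set of degrees of the $(-1)$-eigenspace of $\iota$. If $\la\in\Pi$, then $\la-a\al_i\in\Pi$ for $0\le a\le\ang{h_i,\la}$. The vertices $\infty,(i_1,0),\dots,(i_{r-1},0),(i_r,1)$ form a path in $\widetilde\Gamma^\infty$. So they give a lift of $\gamma$ which is not fixed by $\iota$, and $\La'\in\Pi$. Every other weight of $V(\La')$ lies on an $\al_i$-string starting at a higher weight. By induction, $\Pi$ contains all the weights of $V(\La')$. In particular $\mu\in\Pi$. This means that some lift of $\beta$ has a simple module $\tL$ with $\iota\tL\not\simeq\tL$.

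\smallskip
Suppose now that every minimal lift of $\beta$ is fixed by $\iota$. Since $\iota$ changes the sign of the energy, the minimal and the maximal energy are both zero. So all the lifts are minimal and fixed by $\iota$. Then $\tL$ and $\iota\tL$ belong to the same minimal lift. By Proposition~\ref{prop:spec}~(i) and (ii), they give simple $R^\La(\beta)$-modules with the same character. This contradicts Proposition~\ref{prop:spec}~(iii).
\end{proof}

\begin{thm}\label{th:main}
Let $R$ be a symmetric quiver Hecke algebra over any field, and let $\mu=\La-\beta$ be a weight of $V(\La)$. Then $R^\La(\beta)$ has a loop if and only if $\Gamma(\mu)$ has a multiple edge.
\end{thm}

\begin{proof}
One implication is Theorem~\ref{th:van}. Assume that $\Gamma(\mu)$ has a multiple edge. Take $\tb$ as in Proposition~\ref{prop:asym}, and any simple $\tR^\La(\tb)$-module $\tL$. Let $M$ and $L$ be as in Proposition~\ref{prop:spec}. Suppose that $\Ext^1_{R^\La(\beta)}(L,L)=0$.

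Let $\rho$ be the matrix representation of $\hR^\La(\beta)$ given by a basis of $M$. Applying $q\mapsto q^{-1}$ to the matrices of the generators gives a second representation $\rho'$, and $\rho'\equiv\rho$ modulo $q-1$. Assume that they agree modulo $(q-1)^r$. Then $(q-1)^{-r}(\rho'-\rho)$ reduces to a derivation $R^\La(\beta)\to\End_\bk(L)$, which is inner by our assumption. So after conjugating $\rho'$ by a matrix congruent to $1$ modulo $(q-1)^r$, they agree modulo $(q-1)^{r+1}$.

Since $\cO$ is complete, $\rho$ and $\rho'$ are equivalent. Comparing the eigenvalues in Proposition~\ref{prop:spec}~(i), we obtain $\iota\tb=\tb$. This contradicts the choice of $\tb$.
\end{proof}

In particular, the existence of a loop depends neither on the field nor on the choice of $\mu$ in its Weyl group orbit.

\begin{ex}
For $\mathfrak{gl}_N$, write $\La$ as a partition $(l_1,\dots,l_N)$, and let $\mu^+$ be the decreasing rearrangement of $\mu$. There is a loop if and only if some $i<N$ satisfies
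\[
l_i-l_{i+1}\ge2\qquad\text{and}\qquad l_1+\dots+l_i>\mu^+_1+\dots+\mu^+_i.
\]
For $\La=\La_m+\La_n$ and $\mu=(1^{m+n})$, with $m,n\ge1$, this means that $m=n$. This is the case of the arc algebras in \cite{BDDHMS}.
\end{ex}

\section{Ariki--Koike algebras}

\subsection{Cyclotomic $q$-Schur algebras}

Let $\zeta\in\bk\setminus\{0,1\}$ have multiplicative order $e\le\infty$. Let $\Gamma$ be of type $A_{e-1}^{(1)}$, or $A_\infty$ if $e=\infty$. Take $\kappa_1,\dots,\kappa_\ell\in I$ and set $\La=\sum_a\La_{\kappa_a}$. Let $\cH_n$ be the Ariki--Koike algebra with Hecke parameter $\zeta$, Jucys--Murphy elements $X_k$, and relation $\prod_a(X_1-\zeta^{\kappa_a})=0$. Its blocks are the non-zero algebras $R^\La(\beta)$ with $\Ht(\beta)=n$ (\cite{LM07,BK09}). Nothing below is affected by a field extension, so we take $\bk$ to be algebraically closed.

We recall some results of \cite{DJM}. The algebra $\cH_n$ is cellular. Its cell modules are the Specht modules $S^\la$, indexed by the $\ell$-multipartitions of $n$. The character of $S^\la$ is the sum of the residue sequences of the standard $\la$-tableaux. For a multicomposition $\eta$, set
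\[
m_\eta=x_\eta\prod_{a=2}^{\ell}\ \prod_{k\le|\eta^{(1)}|+\dots+|\eta^{(a-1)}|}(X_k-\zeta^{\kappa_a}),
\]
where $x_\eta$ is the symmetrizer of the Young subgroup. The \emph{cyclotomic $q$-Schur algebra} $\cS_n=\End\bigl(\bigoplus_\eta m_\eta\cH_n\bigr)$ is quasi-hereditary, and its blocks correspond to those of $\cH_n$. The Schur functor $\pi$ sends the Weyl module $\Delta(\la)$ to $S^\la$. The unit map
\begin{equation}\label{eq:unit}
\Delta(\la)\longrightarrow\bigoplus_\eta\Hom(m_\eta\cH_n,S^\la)
\end{equation}
is injective, with image spanned by the semistandard homomorphisms. Hence $\Hom(D,Y)=0$ if $\pi D=0$ and $Y$ has a Weyl filtration.

A block of $\cS_n$ is a \emph{$0$-faithful} cover if $\pi$ is fully faithful on its modules with a Weyl filtration. Equivalently, \eqref{eq:unit} is bijective for every $\la$ in the block. Equivalently again, $\Ext^1(D,Y)=0$ for every simple $D$ in the block with $\pi D=0$ and every $Y$ with a Weyl filtration. We use two known results.

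\begin{enumerate}[(S1)]
\item (\cite{Wa14}) The functors $E_i$ and $F_i$ lift to exact biadjoint functors on the modules over the algebras $\cS_n$. They commute with $\pi$ and preserve Weyl filtrations. They make the Grothendieck group into a Fock space, which is an integrable module.
\item (\cite[Theorem 6.6]{R08b}) If $e\ne2$ and the $\kappa_a$ are pairwise distinct, then every block is $0$-faithful.
\end{enumerate}
In \cite{R08b}, (S2) is stated as $1$-faithfulness over a deformation with semisimple generic fibre. Over a discrete valuation ring this gives $\Ext^1(m_\eta\cH_n,S^\la)=0$. Hence \eqref{eq:unit} stays bijective over the residue field.

\subsection{Loops and faithfulness}

\begin{thm}\label{th:AK}
Let $B$ be the block of $\cH_n$ of weight $\mu$. The following are equivalent.
\begin{enumerate}[\rm(a)]
\item $B$ has no loop.
\item $\Gamma(\mu)$ has no multiple edge.
\item The corresponding block of $\cS_n$ is a $0$-faithful cover of $B$.
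\item The Specht modules in $B$ are pairwise non-isomorphic.
\item Every multipartition $\la$ in $B$ satisfies $\la^{(a)}=\la^{(b)}$ whenever $\kappa_a=\kappa_b$. If $e=2$, its components are moreover self-conjugate.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{th:main} gives the equivalence of (a) and (b). Clearly (c) implies (d). Note also that if $e=2$ and (b) holds, then $J(\mu)$ is empty. Indeed, otherwise $J(\mu)=\{i\}$ with $\ang{h_i,\La}\le1$, and $\mu^+$ could not be dominant.

\medskip\noindent
(b) $\Rightarrow$ (c). We reduce to highest weight vectors, as in \cite{Lo16}. Take a counterexample with $n$ minimal. There are a simple module $D$ of weight $\mu$ with $\pi D=0$, and a module $Y$ with a Weyl filtration, such that $\Ext^1(D,Y)\ne0$. Note that $n>0$.

Suppose that $a=\ep_i([D])>0$ for some $i$. Let $D_0$ be a simple submodule of $E_i^aD$. Then $\pi D_0=0$ and $E_iD_0=0$, and there is a surjection $F_i^aD_0\to D$. Its kernel is killed by $\pi$, so it has no non-zero map to $Y$. Hence $\Ext^1(D,Y)$ embeds in
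\[
\Ext^1(F_i^aD_0,Y)\simeq\Ext^1(D_0,E_i^aY).
\]
By \eqref{eq:sl2} and Lemma~\ref{lem:string}, the weight of $D_0$ also satisfies (b). This contradicts the minimality of $n$.

Thus all the $e_i$ kill $[D]$. So $\mu$ is dominant, and $J(\mu)=\supp(\La-\mu)$ is non-empty. In particular $e\ne2$.

Suppose that $\kappa_a\notin J(\mu)$. Then all the $X_k-\zeta^{\kappa_a}$ are invertible in $B$, and every multipartition in $B$ has empty $a$-th component. Deleting the parameter $\kappa_a$ therefore does not change $B$. Nor does it change the family of non-zero modules $m_\eta B$. Indeed, if $a>1$, we drop the invertible factors of $m_\eta$ and concatenate the components $a-1$ and $a$. If $a=1$, then $m_\eta B=0$ unless $\eta^{(1)}$ is empty. The dominance order on the block is also unchanged. So the two covers are equivalent, with the same Weyl modules.

After all such parameters are deleted, the remaining ones are pairwise distinct by (b). Now (S2) gives a contradiction.

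\medskip\noindent
(b) $\Rightarrow$ (e). Let $\la$ be a multipartition in $B$. Write $\mu=\sum_a\mu_a$, where $\mu_a$ is the weight of $V(\La_{\kappa_a})$ given by $\la^{(a)}$. Choose $w$ with $w\mu=\mu^+$. If $\kappa_a\notin J(\mu)$, then $\La_{\kappa_a}-w\mu_a$ does not involve $\al_{\kappa_a}$, so it vanishes. Then $\la^{(a)}$ is the unique partition of weight $w^{-1}\La_{\kappa_a}$, which is an $e$-core. By (b), this applies to every repeated parameter. If $e=2$, it applies to all the parameters, and $2$-cores are self-conjugate.

\medskip\noindent
It remains to show that (d) and (e) both fail when (b) fails. Take the marked pair and the minimal lift $\tb\ne\iota\tb$ of Proposition~\ref{prop:asym}. There are two possibilities.
\begin{itemize}
\item The pair is $\{\infty,i\}$, with $\kappa_a=\kappa_b=i$ for some $a\ne b$. Then $\widetilde\Gamma$ is a disjoint union of copies of $\Gamma$. We attach $s=1$ to the nodes in the $a$-th component of a multipartition, $s=-1$ to those in the $b$-th component, and $s=0$ to the others. Let $\la'$ be obtained from $\la$ by exchanging these two components.
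\item We have $e=2$ and the pair is $\{0,1\}$. Then $\widetilde\Gamma$ consists of two copies of $A_\infty$. We attach $s=c-r$ to a node in row $r$ and column $c$. Let $\la'$ be obtained from $\la$ by conjugating every component.
\end{itemize}
In both cases, a node of residue $j$ gets the refined residue $(j,s)$. The modules $S^\la$ and $S^{\la'}$ have the same character, and the refined contents of $\la$ and $\la'$ are exchanged by $\iota$.

The algebra $\tR^\La(\tb)$ is Morita equivalent, by convolution, to a tensor product of algebras indexed by the components of $\widetilde\Gamma$. After a field extension, each factor is a block of an Ariki--Koike algebra. By cellularity, the Specht module of a least dominant multipartition in such a block is simple. Hence there are a multipartition $\la$ of refined content $\tb$ and a simple module $\tL$ whose character is the sum of the refined residue sequences of the standard $\la$-tableaux.

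By Proposition~\ref{prop:spec}, $S^\la$ then has the character of a simple $B$-module $L$. Therefore $S^\la\simeq L\simeq S^{\la'}$. Since $\iota\tb\ne\tb$, we have $\la'\ne\la$. So both (d) and (e) fail.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIP} S.~Ariki, K.~Iijima and E.~Park, \emph{Representation type of finite quiver Hecke algebras of type $A^{(1)}_\ell$ for arbitrary parameters}, arXiv:1311.4677.

\bibitem{ASW} S.~Ariki, L.~Song and Q.~Wang, \emph{Representation type of cyclotomic quiver Hecke algebras of type $A^{(1)}_\ell$}, arXiv:2302.14477.

\bibitem{BDDHMS} C.~Bowman, M.~De Visscher, A.~Dell'Arciprete, A.~Hazi, R.~Muth and C.~Stroppel, \emph{Quiver presentations and Schur--Weyl duality for Khovanov arc algebras}, arXiv:2411.15520.

\bibitem{BK09} J.~Brundan and A.~Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. \textbf{178} (2009), 451--484.

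\bibitem{BSW} J.~Brundan, A.~Savage and B.~Webster, \emph{Heisenberg and Kac--Moody categorification}, Selecta Math. (N.S.) \textbf{26} (2020).

\bibitem{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

\bibitem{DJM} R.~Dipper, G.~James and A.~Mathas, \emph{Cyclotomic $q$-Schur algebras}, Math. Z. \textbf{229} (1998), 385--416.

\bibitem{GKM22} H.~Geranios, A.~Kleshchev and L.~Morotti, \emph{On self-extensions of irreducible modules over symmetric groups}, Trans. Amer. Math. Soc. \textbf{375} (2022), 2627--2676.

\bibitem{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. \textbf{128} (1997), 1--19.

\bibitem{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{KK12} S.-J.~Kang and M.~Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. \textbf{190} (2012), 699--742.

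\bibitem{KKOP} M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park, \emph{Localizations for quiver Hecke algebras}, Pure Appl. Math. Q. \textbf{17} (2021), 1465--1548.

\bibitem{KL09} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory \textbf{13} (2009), 309--347.

\bibitem{KL11} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups II}, Trans. Amer. Math. Soc. \textbf{363} (2011), 2685--2700.

\bibitem{KS99} A.~Kleshchev and J.~Sheth, \emph{On extensions of simple modules over symmetric and algebraic groups}, J. Algebra \textbf{221} (1999), 705--722.

\bibitem{Lo16} I.~Losev, \emph{Proof of Varagnolo--Vasserot conjecture on cyclotomic categories $\mathcal O$}, Selecta Math. (N.S.) \textbf{22} (2016), 631--668.

\bibitem{LM07} S.~Lyle and A.~Mathas, \emph{Blocks of cyclotomic Hecke algebras}, Adv. Math. \textbf{216} (2007), 854--878.

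\bibitem{Mo25} L.~Morotti, \emph{On self-extensions of irreducible modules over symmetric groups, II}, arXiv:2505.18316.

\bibitem{R08} R.~Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem{R08b} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. \textbf{8} (2008), 119--158.

\bibitem{Wa14} K.~Wada, \emph{Induction and restriction functors for cyclotomic $q$-Schur algebras}, Osaka J. Math. \textbf{51} (2014).

\bibitem{W17} B.~Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, Forum Math. Sigma \textbf{5} (2017), e27.

\bibitem{W19} B.~Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, Doc. Math. \textbf{24} (2019), 209--250.

\end{thebibliography}

\end{document}
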